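# The hydrodynamic limit of Kawasaki dynamics for the Ising model at every temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the diffusive hydrodynamic limit for Kawasaki dynamics of finite-range Ising ferromagnets, in every dimension and at every temperature. The initial profile is arbitrary and may enter the phase coexistence region. Couplings and jump rates may carry stationary ergodic bond disorder. The limit is an equation of Stefan type with the Green–Kubo conductivity. The proof is a non-gradient method that needs no spectral gap estimate for the Kawasaki dynamics.

## 1. Introduction

### 1.1 Previous results

Faggionato [F1] derived the heat equation for the one-dimensional exclusion process with bond disorder, assuming only a law of large numbers for the environment. Her method reduces the problem to a single random walk, and it now covers all dimensions [F2]. That reduction fails once the particles have an interaction energy, and the system is then in general non-gradient.

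The basic problem [Sp, Part II] is to show that a reversible lattice gas follows
$$\partial_t\rho=\nabla\cdot(\sigma\nabla \mathsf f'(\rho)),$$
where $\mathsf f$ is the free energy and $\sigma$ is the Green–Kubo conductivity. The best results I know are the following.

* **Product measures.** Building on Varadhan's method [V], the limit was proved in [FUY]. Funaki, Gu and Wang [FGW] made it quantitative and also considered bond disorder.
* **Site disorder without interaction.** Faggionato and Martinelli [FM] treated $d\ge3$. Quastel [Q] treated all $d$, under a mixing condition on the disorder.
* **Interacting Gibbs measures.** Varadhan and Yau [VY] proved the limit under mixing conditions that exclude phase transitions; see also [BFG]. Bannai and Sasada [BS] describe [VY] as the only such result for non-gradient models with non-product measures.
* **Phase transitions.** Rezakhanlou [R] treated a gradient Ginzburg–Landau model. For lattice gases, Spohn and Yau [SY] proved that $\sigma$ is positive.

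These results leave open the central example, the Ising model at and below its critical temperature. Varadhan's method needs a spectral gap of order $L^{-2}$ in boxes of side $L$, at all densities, and this estimate is false at low temperature [CCM]. We settle this case.

### 1.2 The model

Let $d\ge1$. The environment $\alpha\in\mathsf A^{\mathbb Z^d}$, with $\mathsf A$ compact metric, has a stationary ergodic law $\mathbb P$. Configurations are $\eta\in\{0,1\}^{\mathbb Z^d}$. A *local function* is a continuous function of finitely many coordinates of $(\alpha,\eta)$.

Write $\tau_x$ for shifts, $\eta^x$ for the flip at $x$, $\eta^{xy}$ for the exchange of $x$ and $y$, and $\nabla_{xy}g=g(\eta^{xy})-g(\eta)$. The letter $b$ denotes a nearest-neighbour bond, and a subscript $i$ stands for the bond $\{0,e_i\}$. Let $\Lambda_L=[-L,L]^d$ and $B_\ell=[0,\ell)^d$ in $\mathbb Z^d$, and let $n_B=\sum_{x\in B}\eta_x$.

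The energy, with the temperature absorbed, is $H=\sum_x\tau_x\mathsf e$ for a local function $\mathsf e$. The rates $c_{\{x,x+e_i\}}=\tau_xc_i$ are strictly positive local functions satisfying detailed balance,
$$c_b(\eta^b)=c_b(\eta)e^{\nabla_bH(\eta)}.$$
Let $R$ bound the ranges of the energy and the rates.

The *Ising ferromagnet* is the case
$$H=-\sum_{\{x,y\}}J_{xy}(\alpha)s_xs_y,\qquad s_x=2\eta_x-1,\qquad J_{xy}\ge0 .$$
One may take, for instance, $c_b=\kappa_b(\alpha)\min(1,e^{-\nabla_bH})$ with random conductances $\kappa_b$.

On the torus $(\mathbb Z/N\mathbb Z)^d$, use the periodic extension of $\alpha|_{B_N}$ and run the process $\eta_t$ with generator $N^2\sum_bc_b\nabla_b$. Its density $\rho^N_t(u)=\eta_t(\lfloor Nu\rfloor)$ lies in the space $\mathcal M$ of measurable maps $\mathbb T^d\to[0,1]$. We give $\mathcal M$ the weak topology, in which it is compact.

Let $H_B$ be the sum of the energy terms supported in $B$, and let $Z_B(\lambda)=\sum_{\eta|_B} e^{\lambda n_B-H_B}$. Define
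$$P(\lambda)=\lim_{\ell\to\infty}\ell^{-d}\,\mathbb E\log Z_{B_\ell}(\lambda),\qquad \mathsf f(\rho)=\sup_\lambda\{\lambda\rho-P(\lambda)\},\qquad q(\lambda)=\frac{e^\lambda}{1+e^\lambda}.$$
Set $\theta(\rho)=q(\lambda)$ for $\rho\in\partial P(\lambda)$, and $\theta(0)=0$, $\theta(1)=1$. Thus $\theta=q\circ\mathsf f'$ is a bounded version of the chemical potential. It is nondecreasing and Lipschitz (Lemma 1), and it is constant on coexistence intervals.

Let $\mathcal G_\lambda$ be the set of shift-invariant laws of $(\alpha,\eta)$ under which $\alpha$ has law $\mathbb P$ and, given $\alpha$, $\eta$ is Gibbs for $H-\lambda\sum_x\eta_x$.

**Definition.** A value $\lambda\in\mathbb R$ is *regular* if both of the following hold.

1. $\mathcal G_\lambda$ consists of one measure $\mu_\lambda$.
2. There is $K$ such that, for infinitely many $L$, almost every $\alpha$ and every boundary condition, the Gibbs measure in $\Lambda_{2L}$ dominates a finite mixture $\sum_jw_j\pi_j$ with $\sum_jw_j\ge1/K$. Each $\pi_j$ is a probability measure whose density with respect to that Gibbs measure does not depend on $\eta|_{\Lambda_L}$, and
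$$\operatorname{Var}_{\pi_j}(g)\le K\sum_x\pi_j\big[(g(\eta^x)-g(\eta))^2\big]\quad\text{for all }g.\tag{1.1}$$

For regular $\lambda$, the conductivity is the symmetric matrix defined by
$$p\cdot\sigma(\lambda)p=\frac12\inf_{g\text{ local}}\sum_{i=1}^d\mu_\lambda\Big[c_i\Big(p_i(\eta_0-\eta_{e_i})+\sum_x\nabla_i\tau_xg\Big)^2\Big].\tag{1.2}$$
It is measurable in $\lambda$, since $\mu_\lambda$ is weakly continuous on the regular set.

Suppose almost every $\lambda$ is regular. Fix a Borel set $\mathcal R\subset(0,1)$ of full measure consisting of values $k=q(\lambda)$ with $\lambda$ regular. Put $A(k)=\sigma(\lambda)/(k(1-k))$ on $\mathcal R$, and $A=I$ elsewhere. We will see that $cI\le A\le CI$. The hydrodynamic equation is
$$\partial_t\rho=\nabla\cdot\big(A(\vartheta)\nabla\vartheta\big),\qquad\vartheta=\theta(\rho).\tag{1.3}$$
A *weak solution* is a distributional solution $\rho\in C([0,T];\mathcal M)$ with $\vartheta\in L^2(0,T;H^1)$. The gradient of a Sobolev function vanishes almost everywhere on the preimage of a null set, so the values of $A$ off $\mathcal R$ are irrelevant.

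### 1.3 Results

**Theorem A.** Suppose Lebesgue-almost every $\lambda$ is regular. For each $\rho_0\in\mathcal M$, equation (1.3) has a unique weak solution $\rho$. For $\mathbb P$-almost every $\alpha$, and any initial laws such that $\rho_0^N\to\rho_0$ in probability,
$$\sup_{t\le T}\Big|\int G\,(\rho^N_t-\rho_t)\,du\Big|\to0\quad\text{in probability},$$
for all $T<\infty$ and $G\in C(\mathbb T^d)$. Moreover, with $S$ denoting Shannon entropy,
$$N^{-d}\big(E H(\eta_t)-S(\eta_t)\big)\to\int\mathsf f(\rho_t)\,du\qquad\text{for every }t>0.$$

**Theorem B.** For every Ising ferromagnet as above, every $\lambda\ne0$ is regular. Hence Theorem A holds in every dimension and at every temperature.

For the nearest-neighbour Ising model with rates invariant under the lattice symmetries, the equation is
$$\partial_t\rho=\Delta\Phi(\rho),\qquad \Phi(\rho)=\int_{-\infty}^{\mathsf f'(\rho)}\sigma(\lambda)\,d\lambda.$$
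The function $\Phi$ is flat on $[\frac{1-m^*}2,\frac{1+m^*}2]$, where $m^*$ is the spontaneous magnetization. A profile with values in this interval does not move on the diffusive time scale.

Condition 2 holds with a single $\pi_j$ whenever Glauber dynamics in cubes has a uniform spectral gap. So Theorem A also covers strongly mixing lattice gases. For product measures with bounded site disorder, it removes the mixing assumption of [Q]. Our rates are bounded above and below, so the degenerate conductances allowed in [F1] are not covered.

### 1.4 Method

The proof has three main parts.

1. Section 3 proves a Liouville theorem for stationary harmonic forms at each regular $\lambda$. It rests on a Caccioppoli inequality valid for every stationary Gibbs measure.
2. Sections 5.1–5.3 show that the gradient of the law of the process converges to a harmonic form, whose slope is the gradient of the chemical potential.
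3. Section 5.4 shows that the regular values account for all the dissipation of free energy. Therefore no current flows at the other values, and we never need to analyse relaxation at coexistence.

The entropy estimates follow [GPV]. The sign used in Lemma 4 is familiar from Bochner-type identities [BCDP]. Long jumps between blocks appear in [Q], and the third part is in the spirit of [SS]. Other borrowed ideas are credited where they occur.

## 2. Preliminaries

Flipping one spin changes $H$ by at most a constant; we call this *finite energy*. Call a set *sparse* if its points are at mutual sup-distances greater than $R$.

Under a Gibbs measure, given the spins outside a finite sparse set, the spins in that set are independent. Their parameters lie in $[q_-,q_+]$, where $q_\pm=q(\lambda\pm C)$. Consequently:

**(M)** This conditional law is a mixture of product measures whose parameters take only the two values $q_-$ and $q_+$.

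Let $\gamma_B(\eta)=-\log\sum e^{-H_B(\xi)}$, where the sum is over $\xi\in\{0,1\}^B$ with $n_B(\xi)=n_B(\eta)$.

**Lemma 1.** The function $\theta$ is well defined, nondecreasing and Lipschitz. If $\mu\in\mathcal G_\lambda$ has density $\rho$, then $\theta(\rho)=q(\lambda)$ and $\ell^{-d}\mu[\gamma_{B_\ell}]\to\mathsf f(\rho)$. This limit also holds for the empty and full states.

*Proof.* Conditioning outside a sparse set gives
$$(\log Z_B)''=\operatorname{Var}(n_B)\ge c|B|q(1-q).$$
So $P-c\log(1+e^\lambda)$ is convex. Also $P-\log(1+e^\lambda)$ is bounded. Hence the intervals $\partial P(\lambda)$ partition $(0,1)$, and $\theta$ is nondecreasing and $1/c$-Lipschitz.

For $B=B_\ell$, the Gibbs property gives, on $\{n_B=n\}$,
$$-\log\mu(n_B=n\mid\alpha)=\gamma_B-\lambda n+\log Z_B(\lambda)+O(\ell^{d-1}).$$
The mean of the left side lies in $[0,\log(\ell^d+1)]$. Thus $\ell^{-d}\mu[\gamma_B]\to\lambda\rho-P(\lambda)$. Since $\gamma_B\ge\lambda'n_B-\log Z_B(\lambda')$ for every $\lambda'$, this limit equals $\mathsf f(\rho)$, and $\rho\in\partial P(\lambda)$.

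For the empty state, use $0\le\log Z_B(\lambda)+H_B(0)\le|B|\log(1+e^{\lambda+C})$ and let $\lambda\to-\infty$. The full state is symmetric. ∎

The next lemma is a form of the moving particle lemma of [SY, Q].

**Lemma 2.** Let $\mu$ be a Gibbs measure on $\mathbb Z^d$ or on the torus, for any $\alpha$ and $\lambda$. Let $\Gamma$ be a shortest lattice path from $x$ to $y$, of length $n$. Suppose an exchange across $b$ from configuration $\xi$ costs $g_b(\xi)\ge0$. Let $\operatorname{cost}(\eta)$ be the least cost of going from $\eta$ to $\eta^{xy}$ in at most $Cn$ exchanges along $\Gamma$. Then
$$\mu[\operatorname{cost}^2]\le Cn\sum_{b\in\Gamma}\mu[g_b^2],$$
for a suitable $C$ independent of $\alpha$ and $\lambda$.

*Proof.* For bounded $n$ this is finite energy. Otherwise choose a sparse set $x=z_0,\dots,z_m=y$ along $\Gamma$, with bounded gaps. Realize the exchange $t_k$ of $z_k$ and $z_{k+1}$ by boundedly many bond exchanges, with total cost $G_k$. Finite energy gives $\sum_k\mu[G_k^2]\le C\sum_b\mu[g_b^2]$. By (M), it suffices to prove
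$$\pi[\operatorname{cost}^2]\le Cm\sum_k\pi[G_k^2]$$
for a product measure $\pi$ on the sites $z_k$, each of which has type $q_+$ or $q_-$.

Exchanging two sites of equal type preserves $\pi$. Any other exchange changes $\pi$ by a bounded factor. The two ends of an ordered list are exchanged by the standard word $t_0\cdots t_{j-1}t_jt_{j-1}\cdots t_0$ in its adjacent transpositions. If the interior entries of the list all have the same type, at most three letters of this word fail to preserve $\pi$.

Apply this word to the list formed by $z_0$, the interior sites of type $q_+$, and $z_m$. Each letter exchanges two sites separated only by sites of type $q_-$. Expand each letter by the standard word again. The resulting word uses each $t_k$ at most four times, and every initial segment changes $\pi$ by a bounded factor. Cauchy–Schwarz finishes the proof. ∎

## 3. A Liouville theorem

Fix $\mu\in\mathcal G_\lambda$. A *form* is a family $\omega_{\{x,x+e_i\}}=\tau_x\omega_i$ with $\omega_i\in L^2(\mu)$ and $\omega_b(\eta^b)=-\omega_b(\eta)$. The inner product is
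$$\langle\omega,\omega'\rangle=\tfrac12\sum_i\mu[c_i\omega_i\omega'_i].$$

A form is *closed* if its sum along every closed sequence of exchanges vanishes almost surely. Closed forms make up a closed subspace. Examples are the *exact* forms $(\mathrm Dg)_b=\sum_x\nabla_b\tau_xg$ with $g$ local, and the forms $\mathsf j^p_i=p_i(\eta_0-\eta_{e_i})$.

A closed form is *harmonic* if it is orthogonal to all exact forms. Let $\omega^p$ be the projection of $\mathsf j^p$ onto the orthogonal complement of the exact forms. It is harmonic, and (1.2) says that
$$\|\omega^p\|^2=p\cdot\sigma p,\qquad\langle\omega^p,\mathsf j^{p'}\rangle=p'\cdot\sigma p.\tag{3.1}$$

For a closed form, let $U(\eta,\eta')$ be its sum along any sequence of exchanges from $\eta$ to $\eta'$. By finite energy, $U$ is well defined on a set of full measure that is stable under finite changes of $\eta$. Put $U_{xy}(\eta)=U(\eta,\eta^{xy})$. Lemma 2 gives
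$$\mu[U_{xy}^2]\le C|x-y|^2\|\omega\|^2.\tag{3.2}$$

For $\omega=\mathsf j^p+\mathrm Dg$ we have $U_{0y}=(p\cdot y)(\eta_0-\eta_y)+O(1)$. Also $\mu(\eta_0\neq\eta_y)\asymp q(\lambda)(1-q(\lambda))$. So (3.2) gives $A\ge cI$. Taking $g=0$ in (1.2) gives $A\le CI$.

If $\lambda$ is regular, then $\mu_\lambda$ is ergodic. Indeed, the spatial average of a local function is invariant under shifts and finite changes. Conditioning on an event determined by this average therefore gives an element of $\mathcal G_\lambda$, so the average is constant.

**Lemma 3 (slope).** Let $\mu$ be ergodic. There is a continuous linear map $\omega\mapsto p(\omega)\in\mathbb R^d$ on closed forms such that
$$\|U_{0y}-(p(\omega)\cdot y)(\eta_0-\eta_y)\|_{L^2(\mu)}=o(|y|).$$
Moreover $p(\omega^p)=p$.

*Proof.* Let $X(x)$ be the first empty site among $x,x+e_1,\dots$, and put
$$V(x,y)=U(\eta^{X(x)},\eta^{X(y)}).$$
This is a shift-covariant additive cocycle. It is integrable by (3.2), Cauchy–Schwarz and the exponential tail of $|X(x)-x|$.

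By the ergodic theorem, $V(0,ne_i)/n$ converges in $L^1$. The limit is invariant under all shifts, because $V(x,x+ne_i)-V(0,ne_i)$ is bounded in $L^1$. So the limit is a constant $p_i$. Adding the coordinate directions gives $\|V(0,y)-p\cdot y\|_1=o(|y|)$.

If $\eta_0=1$ and $\eta_y=0$, then $U_{0y}(\eta)=V(0,y)(\eta^0)$. The opposite case is similar. Finite energy now gives the claim in $L^1$.

Apply Lemma 2 with $g_b=(|\omega_b|-M)_+$. It gives $|U_{0y}|\le CM|y|+\operatorname{cost}$, where $\|\operatorname{cost}\|_2/|y|\to0$ uniformly in $y$ as $M\to\infty$. So $U_{0y}^2/|y|^2$ is uniformly integrable, and the claim holds in $L^2$.

Continuity follows from (3.2). Exact forms have slope $0$ and $\mathsf j^p$ has slope $p$, so $p(\omega^p)=p$. ∎

Fix a nonzero smooth $\chi\ge0$ supported in $(-\frac12,\frac12)^d$, and put $\chi_b=\chi(x/L)$ for $b=\{x,x+e_i\}$.

**Lemma 4 (Caccioppoli inequality).** For any $\mu\in\mathcal G_\lambda$ and any harmonic $\omega$, the function $W_L=\sum_b\chi_bc_b\omega_b$ satisfies
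$$\mu[W_L^2]\le CL^{d-2}\|\omega\|^2.$$

*Proof.* Put $w_b=c_b\omega_b$ and $\mathsf C(b,b')=\mu[w_bw_{b'}]$. The measure $\mu_b=c_b\mu$ is invariant under the exchange $b$. Hence orthogonality to exact forms means that
$$\sum_{b'}\mu[w_{b'}g]=0\quad\text{for all local }g.\tag{3.3}$$
Only finitely many terms of this sum are nonzero.

Call $b,b'$ *far* if their distance exceeds $2R$, and *near* otherwise. For far bonds, the operators $\mathsf P_b=-\frac12\nabla_b$ and $\mathsf P_{b'}$ are commuting orthogonal projections in $L^2(\mu_{bb'})$, where $\mu_{bb'}=c_bc_{b'}\mu$. We have $\mathsf P_b\omega_b=\omega_b$, and closedness gives $\mathsf P_b\omega_{b'}=\mathsf P_{b'}\omega_b$. Therefore
$$\mathsf C(b,b')=\mu_{bb'}[(\mathsf P_{b'}\omega_b)^2]\ge0\qquad\text{for far }b,b'.\tag{3.4}$$

We next show that $\sum_{b'}\mathsf C(b,b')\le0$. Fix $b$, and set
$$\mathcal S=\sum_{b'\text{ far}}c_{b'}\nabla_{b'},\qquad w=\sum_{b'\text{ near}}w_{b'}.$$
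On local functions, $\mathcal S$ is symmetric and nonpositive in $L^2(\mu_b)$, and it commutes with $\mathsf P_b$. For bounded finite-range rates, local functions are a core for the Feller generator [L, Theorem I.3.9]. Applying this for each $\alpha$ shows that $1-\mathcal S$ has dense range in $L^2(\mu_b)$. So $\mathcal S$ is essentially self-adjoint.

For local $g=\mathsf P_bg$ and far $b'$,
$$\mu[w_{b'}c_bg]=\mu_{bb'}[(\mathsf P_b\omega_{b'})g]=\mu_{bb'}[\omega_b\mathsf P_{b'}g].$$
Use this in (3.3) with the test function $c_b\mathsf P_bg$. For every local $g$ we obtain
$$\mu_b[\omega_b\,\mathcal Sg]=2\mu_b[(\mathsf P_bw)g].$$
Thus $\omega_b$ lies in the domain of the closure of $\mathcal S$, and $\mathcal S\omega_b=2\mathsf P_bw$. Approximate $\omega_b$ by local functions in the graph norm and apply Fatou's lemma:
$$2\sum_{\text{far}}\mathsf C(b,b')=\frac12\sum_{\text{far}}\mu_{bb'}[(\nabla_{b'}\omega_b)^2]\le-\mu_b[\omega_b\mathcal S\omega_b]=-2\sum_{\text{near}}\mathsf C(b,b').$$
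So the row sums of $\mathsf C$ converge absolutely and are nonpositive. Finally,
$$\mu[W_L^2]=\sum_b\chi_b^2\sum_{b'}\mathsf C(b,b')-\frac12\sum_{b,b'}\mathsf C(b,b')(\chi_b-\chi_{b'})^2.$$
The first term and the far pairs contribute nonpositively. The near pairs contribute at most $CL^{d-2}\|\omega\|^2$. ∎

The next lemma turns (1.1) into a weak Poincaré inequality at fixed particle number.

**Lemma 5.** Fix $K$ and $q\in(0,1)$. Let $\Pi=\pi\otimes\mathrm{Ber}(q)^{F}$ on $\{0,1\}^V\times\{0,1\}^F$, where $|F|=n$, $|V|\le Kn$, and $\pi$ satisfies (1.1). Let $\mathsf n$ be the total particle number. For $a\ge1$, $n\ge n_0(a)$ and $|v|\le1$,
$$\Pi[\operatorname{Var}(v\mid\mathsf n)]\le \frac Ca+C_a\mathcal E(v),\qquad\mathcal E(v)=\frac1n\sum_{x,y\in V\cup F}\Pi[(\nabla_{xy}v)^2].$$

*Proof.* Write configurations as $(\xi,\zeta)$, with particle numbers $|\xi|$ and $|\zeta|$. Let $\bar v(\xi,j)$ be the uniform average of $v(\xi,\cdot)$ over $|\zeta|=j$, and let it be zero for $j\notin[0,n]$.

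The uniform measure on $\{|\zeta|=j\}$ satisfies the Bernoulli–Laplace inequality $\operatorname{Var}(g)\le\frac Cn\sum_{y,z}E(\nabla_{yz}g)^2$ [DS]. Hence $\Pi[(v-\bar v)^2]\le C\mathcal E(v)$.

Put $h_m(\xi)=\bar v(\xi,m-|\xi|)$ and $j=m-|\xi|$. Removing a uniformly chosen particle of a uniform $\zeta$, or filling a uniformly chosen hole, gives a uniform configuration. By Jensen's inequality, for $0<j<n$,
$$(h_m(\xi^x)-h_m(\xi))^2\le\frac1{\min(j,n-j)}\sum_{y\in F}E\big[(\nabla_{xy}v)^2\,\big|\,\xi,|\zeta|=j\big].\tag{3.5}$$

Let $\phi\in[0,1]$ be a $1/(a\sqrt n)$-Lipschitz function of $|\xi|$. Choose it equal to $1$ within $a\sqrt n$ of the mean of $|\xi|$, and equal to $0$ beyond $2a\sqrt n$. Let $I$ be the set of integers within $a\sqrt n$ of $\Pi[\mathsf n]$. By (1.1) and Chebyshev's inequality,
$$\Pi(\phi\ne1\text{ or }\mathsf n\notin I)\le C/a^2.$$

If $m\in I$ and $\phi(\xi)>0$, then $|j-qn|\le3a\sqrt n$. In this range $\min(j,n-j)\ge cn$ and $\Pi(|\zeta|=j)\ge c_a/\sqrt n$. Apply (1.1) to $\phi h_m$ and use (3.5):
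$$n^{-1/2}\sum_{m\in I}\operatorname{Var}_\pi(\phi h_m)\le C\frac{|I|}{\sqrt n}\frac{|V|}{a^2n}+C_a\mathcal E(v)\le \frac Ca+C_a\mathcal E(v).$$
Since $\Pi(|\zeta|=j)\le C/\sqrt n$ for all $j$, a bound of the same form holds for $\Pi[(\phi\bar v-g(\mathsf n))^2;\mathsf n\in I]$, where $g(m)=\pi[\phi h_m]$. Together these estimates bound $\Pi[(v-g(\mathsf n))^2]$ as required. ∎

**Theorem C.** If $\lambda$ is regular, every harmonic form $\omega$ equals $\omega^{p(\omega)}$.

Equivalently, every closed form is some $\mathsf j^p$ plus a limit of exact forms. This is Varadhan's decomposition, under a hypothesis at the single value $\lambda$.

*Proof.* Subtracting $\omega^{p(\omega)}$, assume that $p(\omega)=0$. Put
$$\kappa=2\|\omega\|^2\int\chi,\qquad E_L=L^{-d}\sum_b\chi_bc_b\omega_b^2\,1_{\{|\omega_b|\le L\}},$$
$$Y_L=|E_L-\kappa|+L^{-2d-2}\sum_{x,y\in\Lambda_{4L}}U_{xy}^2.$$
By the ergodic theorem and Lemma 3, $\delta_L:=\mu[Y_L]+1/L\to0$. By Lemma 4, the variable $L^{2-d}W_L^2+Y_L/\delta_L$ has bounded mean.

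Take $L$ as in the definition of regularity. Choose a sparse set $F_0\subset\Lambda_{4L}\setminus\Lambda_{3L}$ of $2n\asymp L^d$ sites. Condition on $\alpha$ and on the spins outside $\Lambda_{2L}\cup F_0$. The spins in $\Lambda_{2L}$ are then independent of those in $F_0$.

Decompose the law in $\Lambda_{2L}$ by regularity, and the law in $F_0$ by (M). In each component, keep a set $F\subset F_0$ of $n$ sites of one type, and condition on the rest of $F_0$. The resulting measures $\Pi=\pi_j\otimes\mathrm{Ber}(q_\pm)^F$ have total weight at least $1/K$. Hence one of them, carried by configurations on which $U$ is defined, satisfies
$$\Pi[W_L^2]\le CL^{d-2},\qquad\Pi[Y_L]\le C\delta_L.\tag{3.6}$$

Choose a function $u$ on $\{0,1\}^{\Lambda_{2L}\cup F}$ with $\nabla_{xy}u=U_{xy}$. Adding a function of $\mathsf n$, arrange that $u$ has conditional median $0$ given $\mathsf n$. Let $M=L^{1+d/2}$, and let $v$ be $u/M$ truncated to $[-1,1]$.

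By (3.6), $\mathcal E(v)\le C\delta_L$. A mean and a median differ by at most a standard deviation, so Lemma 5 gives
$$\Pi[v^2]\le2\Pi[\operatorname{Var}(v\mid\mathsf n)]\to0.$$

For $b\subset\Lambda_L$, the measure $c_b\Pi$ is invariant under the exchange $b$. Also $\omega_b\nabla_bv\ge0$. If $|v|\le\frac12$ and $|\omega_b|\le L\le M/2$, then $\omega_b\nabla_bv=\omega_b^2/M$. Therefore
$$\frac{L^d}M\Pi\big[E_L;|v|\le\tfrac12\big]\le\sum_b\chi_b\Pi[c_b\omega_b\nabla_bv]=-2\Pi[W_Lv]=o(L^{d/2-1}).$$
The left side is $(\kappa+o(1))L^{d/2-1}$. Hence $\kappa=0$, and so $\omega=0$. ∎

## 4. Proof of Theorem B

By spin-flip symmetry, assume that $h=\lambda/2>0$. Consider all Ising systems on finite sets $V\subset\mathbb Z^d$ with range $R$, couplings in $[0,\bar J]$ and fields $h_x\ge h$. Constants in this section depend only on $d,R,\bar J,h$.

Weak mixing in a nonzero field is known for homogeneous models [CR, O], and Step 3 below is the argument of Martinelli and Olivieri [MO]. We give proofs because we need uniformity over this whole class.

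**Step 1: minus clusters do not penetrate.** Condition on $s=-1$ on a set $D\subset V\setminus\Lambda_{2r}$. In the Edwards–Sokal coupling, spins and open edges have joint weight
$$\prod_xe^{h_xs_x}\prod_{xy\text{ open}}(e^{2J_{xy}}-1)1_{\{s_x=s_y\}}.$$
Let $\mathcal K$ be the set of sites joined to $D$ by open edges, including $D$. Given $\mathcal K$, the remaining spins form the Ising system on $V\setminus\mathcal K$ with free boundary condition. We claim that
$$\Pr(\mathcal K\cap\Lambda_{r+R}\ne\emptyset)\le Ce^{-cr}.\tag{4.1}$$

Let $v_k=|\mathcal K\cap\Lambda_k|$. For $k\le2r$, let $\Gamma_k$ be the set of open edges from $\mathcal K\cap\Lambda_k$ to $\Lambda_k^c$. Then $|\Gamma_k|\le C(v_{k+R}-v_k)$.

On the event $\{\Gamma_k=\Gamma\}$, close the edges of $\Gamma$ and flip $\mathcal K\cap\Lambda_k$ to plus. This map is injective, because the flipped set is the union of the new clusters of the inner endpoints of $\Gamma$. It multiplies the weight by at least $e^{2hv_k-2\bar J|\Gamma|}$. Thus
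$$E[e^{2hv_k};\Gamma_k=\Gamma]\le e^{2\bar J|\Gamma|}.$$
Let $M=Cr^d$ bound the number of edges meeting $\Lambda_{2r}$. Summing over $\Gamma$ gives
$$E\big[e^{2hv_k}(Me^{2\bar J})^{-|\Gamma_k|}\big]\le(1+1/M)^M\le e.$$

Put $m=r/(4R)$. By Markov's inequality, outside an event of probability $Ce^{-cr}$,
$$v_k\le m+a(v_{k+R}-v_k)\quad\text{for all }k\le2r,\qquad a=C\log r.$$
Equivalently, $v_k-m\le\frac a{1+a}(v_{k+R}-m)$. Iterating,
$$v_{\lfloor3r/2\rfloor}\le m+Cr^de^{-cr/\log r}\le m+1$$
for large $r$. A cluster reaching $\Lambda_{r+R}$ would force $v_{\lfloor3r/2\rfloor}\ge r/(2R)-2$. This proves (4.1).

**Step 2: weak mixing.** For $x\in V$ and $B=V\cap(x+\Lambda_{2r})$, we claim that
$$\langle s_x\rangle_B^+-\langle s_x\rangle_B^-\le Ce^{-cr},\tag{4.2}$$
where the superscript gives the spins on $V\setminus B$.

Take $x=0$ and $B'=V\cap\Lambda_r$. With nonnegative fields, magnetizations increase with the couplings (Griffiths' inequality). So Step 1 gives
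$$\langle s_0\rangle_B^-\ge\langle s_0\rangle^{\rm free}_{B'}-Ce^{-cr}.$$
Magnetizations are also concave along nonnegative increments of nonnegative fields [GHS]. Together with monotonicity in the boundary condition, this gives
$$\langle s_0\rangle_B^+\le\langle s_0\rangle_{B'}^+\le\langle s_0\rangle_{B'}^{\rm free}+C\sum_{y\in B'\setminus\Lambda_{r-R}}\langle s_0;s_y\rangle^{\rm free}_{B'}.$$

By the switching lemma [GHS, A], the covariance $\langle s_0;s_y\rangle$ equals $\langle s_0s_y\rangle$ times the probability that $0$ is not connected to the ghost vertex in the sum of two independent random currents with sources $\{0,y\}$ and $\emptyset$. On that event, the cluster of $0$ formed by non-ghost edges contains $y$. It therefore has at least $|y|_\infty/R$ sites, all with zero ghost current.

Given the non-ghost currents, the ghost currents are independent Poisson variables conditioned on their parities. Each vanishes with probability at most $1/\cosh h$. Hence $\langle s_0;s_y\rangle\le(\cosh h)^{-|y|_\infty/R}$, and (4.2) follows.

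**Step 3: a uniform Glauber gap.** Run the rate-one heat-bath dynamics in $V$ under the monotone coupling. Let $\delta(t)$ be the largest probability, over $x\in V$, that the copies started from all plus and all minus disagree at $x$ at time $t$.

Compare with the dynamics in $B$ with plus and minus boundary conditions. Each of these coalesces in unit time with probability at least some $c_r>0$. By (4.2),
$$\delta(t)\le Ce^{-cr}+2(1-c_r)^{\lfloor t\rfloor}.$$
So $\delta(t)\to0$ uniformly over the class.

Let $\mathsf S_t$ be the semigroup, let $g(\eta)=\eta_x$, and let $\eta_t^+$ and $\eta_t$ be the plus copy and a stationary copy. Consider
$$E[\mathsf S_tg(\eta_t^+)-\mathsf S_tg(\eta_t)].$$
The event that the two copies disagree somewhere in $B$ contributes at most $|B|\delta(t)^2$. On its complement, the integrand is at most the nonnegative function $(\mathsf S_t^{B,+}g-\mathsf S_tg)(\eta_t)$. By monotonicity and (4.2), this function has mean at most $Ce^{-cr}$. The same argument for the minus copy gives
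$$\delta(2t)\le Cr^d\delta(t)^2+Ce^{-cr}.$$

Take $r=\lceil C\log(1/\delta(t))\rceil$ and $a_k=-\log\delta(2^kt_0)$, with $t_0$ a large constant. Then
$$a_{k+1}\ge2a_k-d\log a_k-C\ge2a_k-\sqrt{a_k}.$$
So $a_k$ grows geometrically, the product $\prod_k(1-\frac12a_k^{-1/2})$ is bounded below, and $a_k\ge c2^k$. The total variation distance to equilibrium is thus at most $|V|e^{-ct}$ along $t=2^kt_0$. Hence the spectral gap is at least $c$, and (1.1) holds uniformly over the class.

**Step 4: regularity.** By (4.2), the infinite-volume Gibbs measure is unique for every $\alpha$. This gives condition 1.

For condition 2, take any boundary condition for $\Lambda_{2L}$. Absorb its plus spins into the fields, and let $D$ consist of its minus spins within range. Let the $\pi_j$ be the conditional laws given $\mathcal K$, for those values of $\mathcal K$ that avoid $\Lambda_{L+R}$. By (4.1), their total weight tends to one. Their densities do not depend on the spins in $\Lambda_L$. Each is frozen on $\mathcal K$ and is a system of our class off $\mathcal K$, so Step 3 gives (1.1). ∎

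## 5. The macroscopic limit

Assume from now on that almost every $\lambda$ is regular. Fix $\alpha$ such that
$$N^{-d}\sum_{x\in B_N}G(x/N)g(\tau_x\alpha)\to\mathbb E[g]\int G$$
for all continuous $G$ and all local $g(\alpha)$. By the ergodic theorem, almost every $\alpha$ qualifies.

Let $\nu\propto e^{-H}$ on the torus, and let $f=f_t$ be the density of the law of $\eta_t$ with respect to $\nu$. The initial laws are arbitrary in this section. In all cases $f_0\le e^{CN^d}$.

**Tightness.** Let $G$ be smooth. Under the stationary process, increments of $\int G\rho_t^N$ are half the difference of increments of the forward and backward Dynkin martingales (the Lyons–Zheng decomposition). These martingales have jumps $O(N^{-d-1})$, and their predictable quadratic variations grow at rate $O(N^{-d})$.

By the exponential martingale inequality, an oscillation larger than $\varepsilon$ within some time interval of length $\delta$ has stationary probability at most
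$$C\delta^{-1}\exp\{-cN^d\varepsilon^2/(\delta+\varepsilon/N)\}.$$
For small $\delta$ this beats the factor $e^{CN^d}$. So the laws of $\rho^N$ are tight, and their limits have continuous paths.

Call $\Psi$ *cylindrical* if it is a $C^1$ function of finitely many Fourier coefficients of $\rho$. Write $\Psi'(\rho)$ for its $L^2$ gradient.

**Proposition 6.** Let $Q$ be a subsequential limit of the laws of $\rho^N$. Then $E_Q\int_0^T\|\nabla\vartheta\|_2^2\,dt<\infty$, and for cylindrical $\Psi$ and $s<t$,
$$E_Q[\Psi(\rho_t)-\Psi(\rho_s)]=-E_Q\int_s^t\!\!\int\nabla\Psi'(\rho)\cdot A(\vartheta)\nabla\vartheta .$$

The proof occupies the rest of this section.

### 5.1 The limiting harmonic form

Write
$$\mathbf I[\,\cdot\,]=\int_0^Tdt\,N^{-d}\sum_x\nu[\,\cdot\,].$$
Sites, bonds and cubes inside $\mathbf I$ are measured from the base point $x$. A function $\phi(t,\rho,u,\alpha,\eta)$ is evaluated at $(t,\rho^N,x/N,\tau_x\alpha,\tau_x\eta)$.

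Put $z=(t,\rho,u)$ and $dz=dt\,Q(\rho_t\in d\rho)\,du$. A *test function* $\psi(z)$ is a smooth function of $t$, $u$ and finitely many Fourier coefficients of $\rho$, compactly supported in $0<t<T$.

The free energy $\mathcal F_N(t)=N^{-d}(EH(\eta_t)-S(\eta_t))$ is bounded, and
$$\mathcal F_N(s)-\mathcal F_N(t)=\frac{N^2}2\sum_i\mathbf I[1_{(s,t)}c_i\nabla_if\,\nabla_i\log f].\tag{5.1}$$
Hence $\mathbf I[(\nabla_i\sqrt f)^2]\le CN^{-2}$ and $\mathbf I[|\nabla_if|]\le C/N$. Lemma 2 then gives
$$\mathbf I[(\nabla_{xy}\sqrt f)^2]\le C|x-y|^2/N^2.\tag{5.2}$$

Pass to a subsequence along which, for all continuous $\phi$,
$$\mathbf I[f\phi]\to m[\phi],\qquad N\mathbf I[\phi\nabla_if]\to m_i[\phi],$$
for a positive measure $m$ and signed measures $m_i$. Disintegrate $m=dz\,\mu_z$.

A fixed shift or exchange changes $(\rho^N,x/N)$ by $o(1)$. It follows that, for almost every $z$, the measure $\mu_z$ is shift-invariant and each $c_b\mu_z$ is invariant under the exchange $b$. Also $\mu_z$ has environment marginal $\mathbb P$ and density $\rho(u)$.

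Use (5.1), Cauchy–Schwarz and the inequality $(a-a')^2\le\frac{a+a'}2(a-a')\log\frac a{a'}$. For $\phi_i$ supported in the time interval $[s,t]$, they give
$$\Big(\sum_im_i[c_i\phi_i]\Big)^2\le2\liminf_N\big(\mathcal F_N(s)-\mathcal F_N(t)\big)\sum_im[c_i\phi_i^2].$$
Thus $m_i=\omega_im$ with $\omega_i\in L^2(m)$. Writing $\|\cdot\|_z$ for the norm on forms under $\mu_z$,
$$\int1_{(s,t)}\|\omega\|_z^2\,dz\le\liminf_N\big(\mathcal F_N(s)-\mathcal F_N(t)\big).\tag{5.3}$$
The same estimate before the limit shows that short time intervals carry uniformly small mass. So we may insert indicators of time intervals in these limits.

Fix a sequence of exchanges $b_1,\dots,b_n$, with successive configurations $\eta=\eta^{(0)},\dots,\eta^{(n)}$. Then
$$N\mathbf I\big[\phi\,(f(\eta^{(n)})-f(\eta))\big]\to m\Big[\phi\sum_k\omega_{b_k}(\eta^{(k-1)})\Big].\tag{5.4}$$
To see this, telescope, change variables to $\eta^{(k-1)}$ in the $k$-th term, pass to the limit, and change back. The Jacobian is the same local function for $\nu$ and for $m$. Taking $\phi$ supported on $\{\eta^{(n)}=\eta\}$ shows that $\omega$ is a closed form for almost every $z$.

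For any observable $O$, reversibility gives
$$\frac d{dt}\nu[fO]=\nu[f\partial_tO]-\frac{N^2}2\sum_b\nu[c_b\nabla_bf\,\nabla_bO].\tag{5.5}$$
First take $O=N^{-d-1}\sum_x\psi(t,\rho^N,x/N)\tau_xg$, with $g$ local. Both this observable and its time derivative are of order $1/N$. For $b$ at $x$,
$$N^{d+1}\nabla_bO=\psi(t,\rho^N,x/N)(\mathrm Dg)_b+o(1)$$
uniformly. Integrating (5.5) in time gives $\int\psi\langle\omega,\mathrm Dg\rangle_z\,dz=0$. Using countably many $g$, we conclude that **$\omega$ is harmonic for almost every $z$**.

Next take $O=\Psi(\rho^N)$. For $b=\{x,x+e_i\}$,
$$N^{d+1}\nabla_bO=(\eta_x-\eta_{x+e_i})\,\partial_i\Psi'(\rho^N)(x/N)+o(1).$$
We obtain
$$E_Q[\Psi(\rho_t)-\Psi(\rho_s)]=\int1_{(s,t)}\,j\cdot\nabla\Psi'(\rho)\,dz,\qquad j_i(z)=-\langle\omega,\mathsf j^{e_i}\rangle_z.\tag{5.6}$$
It remains to identify the current $j\in L^2(dz)$.

### 5.2 Local equilibrium

Let $k_x=(1-\eta_x)e^{H(\eta)-H(\eta^x)}$. Then
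$$\nu[k_x\,g(\eta^x)]=\nu[\eta_x\,g].\tag{5.7}$$
For a cube $B$, let $\bar\eta_B$, $\bar k_B$ and $F_B$ be the averages over $x\in B$ of $\eta_x$, $k_x$ and $k_xf(\eta^x)$. Put
$$a_B=\bar\eta_B+\bar k_B\in[c,C],\qquad\theta_B=\bar\eta_B/a_B.$$
The quantity $\theta_B$ will measure the local value of $\vartheta$. For two cubes, define
$$D_{BB'}=\frac{\bar k_BF_{B'}-\bar k_{B'}F_B}{a_Ba_{B'}}=\frac1{a_Ba_{B'}}\operatorname*{Av}_{x\in B,\,y\in B'}k_xk_y\big(f(\eta^y)-f(\eta^x)\big).\tag{5.8}$$

Let $r\le N/100$. A cube is *at scale $r$* if it lies in $\Lambda_{10r}$ and has side in $[r,2r]$. A bounded function is *slow* if one flip changes it by $O(r^{-d})$. Write $\|\phi\|_f^2=\mathbf I[f\phi^2]$. For slow $\phi$ and cubes at scale $r$,
$$\mathbf I[|\phi D_{BB'}|]\le C\frac rN\big(\|\phi\|_f+r^{-d}\big),\tag{5.9}$$
$$\mathbf I[\phi D_{BB'}]=\mathbf I[f\phi(\theta_{B'}-\theta_B)]+O(r^{-d}).\tag{5.10}$$
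For (5.9), factor $f(\eta^y)-f(\eta^x)$ as a difference of squares, then use Cauchy–Schwarz, (5.2) and (5.7). For (5.10), use (5.7) to replace $F_B$ by $f\bar\eta_B$ and $F_{B'}$ by $f\bar\eta_{B'}$; their coefficients are slow.

Taking $\phi=\theta_{B'}-\theta_B$ in these two estimates yields
$$\|\theta_{B'}-\theta_B\|_f\le C(r/N+r^{-d/2}).\tag{5.11}$$
Summing over dyadic scales gives, for $\ell\le r$ and $y\in B_r$,
$$\|\theta_{y+B_\ell}-\theta_{B_r}\|_f\le C(r/N+\ell^{-d/2}).\tag{5.12}$$

**Lemma 7.** For almost every $z$, we have $\theta_{B_\ell}\to\vartheta=\theta(\rho(u))$ $\mu_z$-almost surely. If $\vartheta=q(\lambda)$, then $\mu_z\in\mathcal G_\lambda$. If $\vartheta$ is $0$ or $1$, then $\mu_z$ is the empty or full state.

*Proof.* Let $\bar\eta,\bar k,\Theta$ be the ergodic limits of $\bar\eta_{B_\ell},\bar k_{B_\ell},\theta_{B_\ell}$. They are invariant under shifts and finite changes.

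Let $g$ be local and independent of $\eta_0$. For distant $y$, the exchange invariance of the measures $c_b\mu_z$ gives $\mu_z[g(\eta_0k_y-k_0\eta_y)]=0$. Average over $y$, extend to bounded measurable $g$, and divide by $\bar\eta+\bar k$:
$$\mu_z\big[g\,((1-\Theta)\eta_0-\Theta k_0)\big]=0\qquad\text{whenever $g$ does not depend on }\eta_0.$$
These are the single-site Gibbs equations with $q(\lambda)=\Theta$. Conditionally on $(\bar\eta,\Theta)$, the environment still has law $\mathbb P$, by ergodicity. So the conditional measure belongs to $\mathcal G_\lambda$, or is empty or full. Lemma 1 gives $\Theta=\theta(\bar\eta)$.

It remains to show that $\Theta=\vartheta$. Let $r=\lfloor\varepsilon N\rfloor$, and take limits in the order $N\to\infty$, $\ell\to\infty$, $\varepsilon\to0$. By (5.12) and the identity $\Theta=\theta(\bar\eta)$,
$$\operatorname*{Av}_{y\in B_r}\mathbf I\big[f\,|\theta(\bar\eta_{y+B_\ell})-\theta_{B_r}|\big]\to0.$$
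The function $\theta$ is continuous and its level sets are intervals. By compactness, for each $\delta>0$ there is $C_\delta$ such that, for all numbers $x_y,k\in[0,1]$,
$$|\theta(\operatorname{Av}x_y)-k|\le\delta+C_\delta\operatorname{Av}|\theta(x_y)-k|.$$
Using (5.12) again, we get $\mathbf I[f|\theta(\bar\eta_{B_r})-\theta_{B_\ell}|]\to0$. As $N\to\infty$, the variable $\bar\eta_{B_r}$ becomes the average of $\rho$ over $u+[0,\varepsilon]^d$. Lebesgue differentiation gives $m[|\vartheta-\Theta|]=0$. ∎

Now take $r\in[\varepsilon N/2,\varepsilon N]$, $B=B_r$ and $B'=B+re_i$. For smooth $\varphi$, summation by parts, (5.12) and Lemma 7 give
$$\frac Nr\mathbf I\big[f\psi\,(\varphi(\theta_{B'})-\varphi(\theta_B))\big]\to-\int\varphi(\vartheta)\,\partial_i\psi\,dz\tag{5.13}$$
as $N\to\infty$ and then $\varepsilon\to0$. For $\varphi(k)=k$, (5.11) bounds this limit by $C\|\psi\|_{L^2(dz)}$. Hence $\nabla\vartheta\in L^2(dz)$, which is the first assertion of Proposition 6.

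### 5.3 The slope of the limiting form

Let $\mathcal Z=\{z:\vartheta\in\mathcal R\}$.

**Lemma 8.** For almost every $z\in\mathcal Z$, the slope of $\omega$ is $p=\nabla\vartheta/(\vartheta(1-\vartheta))$.

*Proof.* Fix a test function $\psi$ and a direction $i$. Put $\beta_B=1-\theta_B$ and
$$\mathcal T(B,B')=\mathbf I[\psi\beta_BD_{BB'}],\qquad\mathcal T_r=\frac Nr\mathcal T(B_r,B_r+re_i).$$
We show that $\mathcal T_r$ hardly depends on $r$, and then evaluate it at a macroscopic and at a microscopic scale.

*Changing the scale.* For three cubes at scale $r$, labelled $1,2,3$, definition (5.8) gives the identity
$$\beta_2D_{13}=\beta_3D_{12}+\beta_1D_{23}.$$
Therefore
$$\mathcal T(1,3)-\mathcal T(1,2)-\mathcal T(2,3)=\mathbf I\big[\psi\{(\beta_1-\beta_2)(D_{13}+D_{23})+(\beta_3-\beta_1)D_{12}\}\big].$$
By (5.9) and (5.11), this is $O\big(\frac rN(\frac rN+r^{-d/2})\big)$. Since $\mathcal T(B,B)=0$, the function $\mathcal T$ is also antisymmetric up to this error. By (5.9) and the smoothness of $\psi$, translating both cubes by $O(r)$ changes $\mathcal T$ by $O(r^2/N^2)$.

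Apply these facts along the chain
$$B_{2r},\quad B_r,\quad B_r+re_i,\quad B_r+2re_i,\quad B_{2r}+2re_i.$$
Up to the stated errors, the first and last steps cancel and the two middle steps agree. So
$$|\mathcal T_{2r}-\mathcal T_r|\le C(r/N+r^{-d/2}).$$
For powers of two $\ell\le r$ with $r\in[\varepsilon N/2,\varepsilon N]$, it follows that
$$|\mathcal T_r-\mathcal T_\ell|\le C(\varepsilon+\ell^{-d/2}).\tag{5.14}$$

*The macroscopic scale.* Let $\varphi(k)=k-k^2/2$. By (5.10) and (5.11), $\mathcal T_r$ differs from the left side of (5.13) by $O(\varepsilon)+o(1)$. Hence
$$\mathcal T_r\to\int\psi(1-\vartheta)\partial_i\vartheta\,dz.$$

*The microscopic scale.* Let $B=B_\ell$ and $B'=B+\ell e_i$. By (5.7) and (5.4), $\mathcal T_\ell\to\int\psi g_\ell\,dz$ as $N\to\infty$, where
$$g_\ell(z)=\frac1\ell\operatorname*{Av}_{x\in B,\,y\in B'}\mu_z\Big[\eta_x\,\Big(\frac{\beta_Bk_y}{a_Ba_{B'}}\Big)(\eta^x)\,U_{xy}\Big].$$
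By Lemma 7 and (3.2), $|g_\ell(z)|\le C\|\omega\|_z$ for almost every $z$. So (5.14) shows that $g_\ell\to(1-\vartheta)\partial_i\vartheta$ weakly in $L^2(dz)$.

On $\mathcal Z$, Lemma 3 lets us replace $U_{xy}$ by $p\cdot(y-x)$ in $g_\ell$. The ergodic theorem then gives
$$g_\ell\to(1-\vartheta)\frac{\bar\eta\,\bar k}{(\bar\eta+\bar k)^2}\,p_i=\vartheta(1-\vartheta)^2p_i.$$
Comparing the two limits proves the lemma. ∎

By Theorem C and (3.1),
$$j=-A(\vartheta)\nabla\vartheta,\qquad\|\omega\|_z^2=\frac{\nabla\vartheta\cdot A(\vartheta)\nabla\vartheta}{\vartheta(1-\vartheta)}\qquad\text{a.e. on }\mathcal Z.\tag{5.15}$$

### 5.4 No current flows at the exceptional values

Off $\mathcal Z$ we have $\nabla\vartheta=0$ almost everywhere, since $\mathcal R$ has full measure. We must show that $j=0$ there too. Put $\mathcal F(t)=E_Q\int\mathsf f(\rho_t)\,du$.

**Lemma 9.** $\mathcal F_N\to\mathcal F$ as distributions on $(0,T)$.

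*Proof.* Tile the torus by cubes $B$ of side $\ell$, leaving out $O(\ell N^{d-1})$ sites. Then $H=\sum_BH_B+O(N^d/\ell+\ell N^{d-1})$. The chain rule for entropy gives
$$\sum_BS(\eta|_B\mid n_B,\eta|_{B^c})\le S(\eta)\le\sum_B\big(S(\eta|_B\mid n_B)+\log(\ell^d+1)\big)+O(\ell N^{d-1}).$$
By the Gibbs variational inequality, $EH_B-S(\eta|_B\mid n_B)\ge E\gamma_B$. In the other direction,
$$EH_B-S(\eta|_B\mid n_B,\eta|_{B^c})=E\gamma_B+O(\ell^{d-1})+\mathcal H_B.$$
Here $\mathcal H_B$ is the mean relative entropy of $f\nu$ with respect to $\nu$, both conditioned on $(n_B,\eta|_{B^c})$. The logarithmic Sobolev inequality for a finite irreducible chain gives
$$\mathcal H_B\le C_\ell\sum_{b\subset B}\nu[(\nabla_b\sqrt f)^2].$$
The size of $C_\ell$ does not matter. Averaging over translates of the tiling,
$$\int_0^T\Big|\mathcal F_N(t)-N^{-d}\sum_x\ell^{-d}\nu[f_t\gamma_{x+B_\ell}]\Big|\,dt\le \frac{C\log\ell}{\ell}+\frac{C_\ell}N.$$
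Let $N\to\infty$ and then $\ell\to\infty$. Lemmas 1 and 7 give $\ell^{-d}\mu_z[\gamma_{B_\ell}]\to\mathsf f(\rho(u))$, and bounded convergence finishes the proof. ∎

**Lemma 10.** For all $s<t$,
$$\mathcal F(s)-\mathcal F(t)=\int1_{(s,t)}1_{\mathcal Z}\|\omega\|_z^2\,dz.$$

*Proof.* Fix $M$. For $\rho\in H^{-1}$, define
$$\Psi_\varepsilon(\rho)=\sup\Big\{\langle\rho,G\rangle-\int P(G)\,du-\frac\varepsilon2\|G\|_{H^1}^2:\ G\in H^1,\ |G|\le M\Big\}.$$
This is the conjugate of a strongly convex function. So it is $C^1$ on $H^{-1}$, and its derivative is the maximizer $G_\varepsilon(\rho)$, which is Lipschitz from $H^{-1}$ to $H^1$. Composing with Fourier projections and passing to the limit shows that (5.6) holds for $\Psi_\varepsilon$.

For $\rho\in\mathcal M$, as $\varepsilon\downarrow0$,
$$\Psi_\varepsilon(\rho)\uparrow\int\mathsf f_M(\rho)\,du,\qquad\mathsf f_M(\rho)=\max_{|\lambda|\le M}\{\lambda\rho-P(\lambda)\}.$$
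The unique pointwise maximizer $G_0$ is $q^{-1}(\vartheta)$ truncated to $[-M,M]$.

Suppose $\vartheta\in H^1$. Then $G_0\in H^1$, and comparison with $G_0$ gives $\|G_\varepsilon\|_{H^1}\le\|G_0\|_{H^1}$. Every weak limit of $G_\varepsilon$ maximizes the functional with $\varepsilon=0$, so it equals $G_0$. Hence $G_\varepsilon\to G_0$ strongly in $H^1$.

By dominated convergence, (5.6) holds for $\Psi=\int\mathsf f_M(\rho)\,du$, with
$$\nabla\Psi'=\nabla G_0=1_{\{|q^{-1}(\vartheta)|<M\}}\frac{\nabla\vartheta}{\vartheta(1-\vartheta)}.$$
This gradient vanishes off $\mathcal Z$. Use (5.15) on $\mathcal Z$, and let $M\to\infty$ by monotone convergence. ∎

By Lemma 10, $\mathcal F$ is continuous. Each $\mathcal F_N$ is monotone, so Lemma 9 gives
$$\mathcal F_N(t)\to\mathcal F(t)\qquad\text{for all }0<t<T.\tag{5.16}$$
Now (5.3) and Lemma 10 yield
$$\int1_{(s,t)}\|\omega\|_z^2\,dz\le\int1_{(s,t)}1_{\mathcal Z}\|\omega\|_z^2\,dz.$$
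Thus $\omega=0$ off $\mathcal Z$, and $j=-A(\vartheta)\nabla\vartheta$ almost everywhere. With (5.6), this proves Proposition 6. ∎

## 6. Uniqueness and the proof of Theorem A

The matrix $A$ is only known to be measurable, and $\theta$ may have flat parts. We adapt the kinetic method of Chen and Perthame [CP], using a test function of the kind introduced for Stefan problems in [BP].

**Proposition 11.** A weak solution of (1.3) is determined by its initial value.

*Proof.* Let $\rho$ be a weak solution and put $a=A(\vartheta)\nabla\vartheta$. Then $\rho\in H^1(0,T;H^{-1})$.

We use the following chain rule [B, Lemme 3.3]. Suppose a convex lower semicontinuous functional on a Hilbert space has a square-integrable selection of subgradients along an $H^1$ curve. Then it is absolutely continuous along the curve, and its derivative is the pairing of that selection with the velocity.

Let $g(u,k)$ be Lipschitz and nondecreasing in $k$, and let $r\in[0,1]$. Applied in $H^{-1}$, the chain rule gives
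$$\Big[\int\!\!\int_r^{\rho(u)}g(u,\theta(r'))\,dr'\,du\Big]_s^t=-\int_s^t\!\!\int\nabla[g(u,\vartheta)]\cdot a.\tag{6.1}$$
Define the distributions
$$n_r=-\partial_t(\rho-r)_++\nabla\cdot(1_{\{\vartheta>\theta(r)\}}a).$$
Note that $n_0=n_1=0$.

*Step 1: $n_r\ge0$.* Let $\varphi\ge0$ and $0\le\zeta\le1$ be smooth functions of $u$. In (6.1), take $g$ to be $\varphi$ times the truncation to $[0,1]$ of $\zeta+(k-\theta(r))/\delta$.

The term containing $\nabla\vartheta/\delta$ is nonpositive. The term containing $\nabla\zeta$ is supported on $\{|\vartheta-\theta(r)|\le\delta\}$, and it vanishes as $\delta\to0$. The inner integral on the left tends to
$$\varphi\int_r^\rho\big(1_{\{\theta(r')>\theta(r)\}}+\zeta1_{\{\theta(r')=\theta(r)\}}\big)\,dr'.$$
This is at most $\varphi(\rho-r)_+$, with equality when $\zeta=1_{\{\rho>r\}}$. Letting $\zeta\to1_{\{\rho_t>r\}}$ in $L^1$ gives
$$\Big[\int\varphi(\rho-r)_+\Big]_s^t\le-\int_s^t\!\!\int1_{\{\vartheta>\theta(r)\}}\nabla\varphi\cdot a.$$
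So $n_r\ge0$. Taking $\varphi=1$ and integrating in $r$ also gives $\|\rho_t\|_2\le\|\rho_0\|_2$. With weak continuity, this shows that $\rho_t\to\rho_0$ strongly as $t\to0$.

*Step 2: the dissipation.* Let $r(k)$ be the inverse of $\theta$, defined off a countable set. For an interval $I\subset[0,1]$, take $g=\varphi(u)|I\cap[0,k]|$ and $r=0$ in (6.1). This gives
$$\int_In_{r(k)}\,dk=1_{\{\vartheta\in I\}}\,a\cdot\nabla\vartheta.\tag{6.2}$$

Let $\iota\ge0$ be a mollifier in $(t,u)$, and work away from the ends of the time interval. Put
$$X(r)=\iota*1_{\{\rho>r\}},\qquad Z(k)=\iota*1_{\{\vartheta>k\}},\qquad e_r=\iota*n_r.$$
For bounded Borel matrices $\mathsf M(k)$, the Sobolev chain rule gives
$$\iota*(\mathsf M(\vartheta)\nabla\vartheta)=\int_0^1\mathsf M(k)\nabla Z(k)\,dk.\tag{6.3}$$
Take $\mathsf M=1_IA^{1/2}$, apply Cauchy–Schwarz and (6.2), and shrink $I$ to a point. With $Z'=\partial_kZ$, we get
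$$|A(k)^{1/2}\nabla Z(k)|^2\le e_{r(k)}\,|Z'(k)|\quad\text{for a.e. }k.\tag{6.4}$$
By (6.3), $e_r$ is Lipschitz in $r$, and
$$\partial_tX(r)=\partial_re_r+\theta'(r)\,[\nabla\cdot(A\nabla Z)](\theta(r)).$$

*Step 3: comparison.* Mark the objects of a second solution with tildes. The measure $-d\tilde Z$ is the image of $-d\tilde X$ under $\theta$. Since $e_r\ge0$ and $e_0=e_1=0$, integration by parts gives
$$\int(1-\tilde X)\,\partial_re_r\,dr\le-\int e_{r(k)}|\tilde Z'|\,dk.$$
The term $-\int X\partial_r\tilde e_r\,dr$ is treated in the same way. Also $X(r(k))=Z(k)$ for almost every $k$. Therefore
$$\frac d{dt}\iint X(1-\tilde X)\,dr\,du\le\iint\big(2\nabla Z\cdot A\nabla\tilde Z-e_{r(k)}|\tilde Z'|-\tilde e_{r(k)}|Z'|\big)\,dk\,du.$$
The right side is nonpositive by (6.4) and the arithmetic–geometric mean inequality.

Removing the mollifier shows that $\int(\rho_t-\tilde\rho_t)_+\,du$ is nonincreasing outside a null set of times. Strong continuity at $t=0$ and weak continuity at all times give uniqueness. ∎

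**Proof of Theorem A.** Let $Q$ be a subsequential limit. Fix a time $s$, and reweight the process by a positive continuous function of finitely many of the variables $\rho^N_{s'}$, $s'\le s$. After normalization, the process from time $s$ onward is the same Markov process with a different initial law. Proposition 6 applies to it. Hence, for each cylindrical $\Psi$,
$$\Psi(\rho_t)-\Psi(\rho_0)+\int_0^t\!\!\int\nabla\Psi'(\rho)\cdot A(\vartheta)\nabla\vartheta$$
is a continuous $Q$-martingale.

Apply this to $\Psi=\int G\rho$, with $G$ a trigonometric polynomial, and to $\Psi^2$. By Itô's formula, the first martingale has zero quadratic variation, so it vanishes. Thus $Q$ is carried by weak solutions of (1.3) starting from $\rho_0$.

Every $\rho_0\in\mathcal M$ is a weak limit of configurations, so weak solutions exist. By Proposition 11, $Q$ is the point mass at the unique one. The limit path is continuous, so the convergence is uniform in time. The convergence of the free energy is (5.16), since $T$ is arbitrary. ∎
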